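\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\osc}{\mathrm{osc}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Isoperimetric inequalities for the Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We prove that the Dehn function of the Torelli group of a surface of
  genus at least $4$ is at least cubic. In particular, this group is
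  neither automatic nor $\mathrm{CAT}(0)$. In the same range of genera,
  a group between the Torelli group and the mapping class group has
  quadratic Dehn function only if it has finite index in the latter.
\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be a closed oriented surface of genus $g$. The \emph{Torelli
group} $\I(S)$ consists of those elements of the mapping class group
$\Map(S)$ which act trivially on $H_1(S;\ZZ)$. It is a normal subgroup
with quotient $\Sp(2g,\ZZ)$.

Johnson \cite{J83} proved that $\I(S)$ is finitely generated for
$g\geq 3$, so it has a large-scale geometry of its own. This geometry
is not inherited from the mapping class group: by a theorem of
Broaddus, Farb and Putman \cite{BFP11}, the inclusion is at least
exponentially distorted.

A basic test for nonpositive curvature of a group is its \emph{Dehn
function}. A group which is automatic \cite{E92}, $\mathrm{CAT}(0)$,
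semihyperbolic \cite{BH99} or hierarchically hyperbolic \cite{BHS19}
satisfies a \emph{quadratic isoperimetric inequality}: it is finitely
presented and its Dehn function is at most quadratic. The mapping class
group passes this test by Mosher's theorem \cite{Mo95}. For a subgroup,
distortion does not predict the outcome. Hamenst\"adt and Hensel showed
that the handlebody group is exponentially distorted in every genus
$g\geq2$ \cite{HH11a}, and that its Dehn function is quadratic for
$g=2$ but exponential for $g\geq 3$ \cite{HH11b,HH18}. Their lower
bound is pulled back from $\mathrm{Out}(F_g)$.

For the Torelli group, finite presentability is a classical problem.
Gaifullin \cite{Ga26a} recently proved that $H_2(\I(S);\ZZ)$ is
finitely generated for $g\geq 4$, which removes the first obstruction.
We show that no finite presentation can have a quadratic Dehn function.
We regard the Dehn function of a group without a finite presentation as
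infinite; Theorem~\ref{thm:main} below is a quantitative statement
which does not refer to any presentation.

\begin{theorem}\label{thm:cubic}
  For $g\geq 4$, the Dehn function of $\I(S)$ is at least cubic. The
  same is true for every finitely generated subgroup of $\Map(S)$ which
  contains a finite index subgroup of $\I(S)$ and fixes a nonzero class
  in $H^1(S;\ZZ)$.
\end{theorem}

\begin{cor}\label{cor:npc}
  For $g\geq 4$, the Torelli group is not quasi-isometric to any
  automatic, $\mathrm{CAT}(0)$, semihyperbolic or hierarchically
  hyperbolic group. None of its asymptotic cones is simply connected.
\end{cor}

Our method also decides which groups above the Torelli group pass the
test, and it applies to the Johnson filtration below it.

\begin{theorem}\label{thm:above}
  Let $g\geq 4$. A subgroup of $\Map(S)$ containing $\I(S)$ satisfies a
  quadratic isoperimetric inequality if and only if it has finite index
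  in $\Map(S)$.
\end{theorem}

\begin{theorem}\label{thm:below}
  For $g\geq 5$, neither the Johnson kernel nor any deeper term of the
  Johnson filtration satisfies a quadratic isoperimetric inequality.
\end{theorem}

All three theorems come from commutators $[x^m,y^m]$, where $x$ and $y$
are pseudo-Anosov on disjoint subsurfaces. A quadratic filling of such a
loop has to make progress in both subsurfaces at the same time. We find
pairs of subsurfaces such that one can make progress at unit speed in
either of them somewhere in the Torelli group, but nowhere in both. The
obstruction is seen in an infinite cyclic cover of $S$: however the pair
is moved by the Torelli group, one of the two subsurfaces has a lift
which extends over many sheets.

Several ingredients are borrowed. Subsurface projections and their
contraction properties are due to Masur and Minsky \cite{MM00} and
Behrstock \cite{Be06}. Counting sheets in a cyclic cover is how distance
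between homologous multicurves is measured by Hatcher \cite{Ha08} and
Irmer \cite{Ir12}. We pass from length to area by Besicovitch's
argument. Our loops resemble those which give polynomial lower bounds
for Bestvina--Brady groups (see \cite{ABDDY13}).

Section~\ref{sec:frozen} gives two conditions under which a subsurface
projection is almost constant on a large ball.
Section~\ref{sec:rectangles} turns them into area estimates.
Theorems~\ref{thm:cubic} and~\ref{thm:below} and the corollary are
proved in Section~\ref{sec:torelli}, and Theorem~\ref{thm:above} in
Section~\ref{sec:above}.

\section{Frozen subsurfaces}\label{sec:frozen}
This section contains the geometric input for our estimates. We fix a
hyperbolic metric on $S$, and a subgroup $\Gamma<\Map(S)$ with a finite
symmetric generating set. The word norm of $h\in\Gamma$ is written
$|h|$. A constant is \emph{uniform} if it depends only on such fixed
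choices, and in particular not on a subsurface.

\medskip
By a \emph{subsurface} we mean a compact connected surface $Y\subset S$
of negative Euler characteristic, not a pair of pants, whose boundary is
nonempty and consists of essential, pairwise non-isotopic curves.
Subsurfaces are taken up to isotopy and are always represented with
geodesic boundary.

The vertices of the \emph{arc graph} $\A(Y)$ are the classes of essential
simple proper arcs in $Y$, where endpoints may slide along $\partial Y$.
Edges correspond to disjointness. Two arcs which meet in $i$ points have
distance at most $i+1$. We call $x\in\Map(S)$ \emph{pseudo-Anosov on $Y$}
if it is supported in $Y$ and its restriction to $Y$ is pseudo-Anosov.
Such an element has positive translation length in the curve graph of $Y$
\cite{MM99}, and $\A(Y)$ maps to that graph by an equivariant coarsely
Lipschitz map. So there is a number $c_0>0$ with
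\begin{equation}\label{eq:pa}
  d_{\A(Y)}(\alpha,x^m\alpha)\geq c_0m
  \qquad\text{for all }\alpha\in\A(Y),\ m\geq0 .
\end{equation}

Fix a finite collection $\mu$ of simple closed geodesics which cuts $S$
into disks. Every geodesic segment longer than some uniform constant
crosses a curve of $\mu$ transversely. For $h\in\Gamma$ let
$\pi_Y(h)\subset\A(Y)$ be the set of arcs in which the geodesic
representatives of the curves of $h(\mu)$ cross $Y$. This set is not
empty, and
\[ \pi_{fY}(fh)=f\,\pi_Y(h)\qquad (f,h\in\Gamma). \]
In particular, $\pi_Y(fh)=\pi_Y(h)$ if $f$ is supported outside the
interior of $Y$. For a generator $s$, the curves of $\mu\cup s(\mu)$ have
uniformly bounded intersection numbers. By equivariance, there is thus a
uniform number $B\geq1$ such that
\begin{equation}\label{eq:lip}
  \diam\bigl(\pi_Y(h)\cup\pi_Y(hs)\bigr)\leq B
\end{equation}
for all $Y$, all $h\in\Gamma$ and all generators $s$.

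\begin{defi}
  Let $r\geq1$. A subsurface $Y$ is \emph{$r$-frozen at $h\in\Gamma$} if
  for every $w\in\Gamma$ with $|w|\leq r$, each arc of $\pi_Y(hw)$ is at
  distance at most $1$ from some arc of $\pi_Y(h)$.
\end{defi}

In this case the image under $\pi_Y$ of the ball of radius $r$ about $h$
has diameter at most $B+2$. Note that $Y$ is $r$-frozen at $h$ if and
only if $h^{-1}Y$ is $r$-frozen at $1$. Our first lemma is a soft form of
the contraction property of subsurface projections.

\begin{lemma}\label{lem:long}
  For every $r$, all but finitely many subsurfaces are $r$-frozen at $1$.
\end{lemma}
\begin{proof}
  Consider the finitely many geodesics in the collections $w(\mu)$ with
  $|w|\leq r$. Let $P$ be the finite set of points at which two of them
  cross. Only finitely many subsurfaces have boundary length below a
  given bound. If $\partial Y$ is long enough, then some curve of $\mu$
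  crosses $Y$ in more than $|P|$ arcs, and one of these arcs misses $P$.
  Every arc of $\pi_Y(w)$ with $|w|\leq r$ is equal to this arc or
  disjoint from it.
\end{proof}

For the rest of this section suppose that $\Gamma$ fixes a class
$z\in H^1(S;\ZZ)$, and represent $z$ by a smooth closed one-form $\zeta$.
If $z$ vanishes on $H_1(Y)$, then $\zeta|_Y=d\theta$ for a function
$\theta$ on $Y$. We call $\max\theta-\min\theta$ the \emph{width} of $Y$.
It measures the number of sheets met by a lift of $Y$ to the cyclic cover
defined by $z$. The point of the next lemma is that the bound is linear.

\begin{lemma}\label{lem:wide}
  There is a uniform number $C>0$ such that for all $r\geq1$, every
  subsurface of width at least $Cr$ is $r$-frozen at $1$.
\end{lemma}
\begin{proof}
  For a path $\alpha$ in $S$, let $\osc(\alpha)$ be the maximum of
  $|\int_\beta\zeta|$ over all subpaths $\beta$ of $\alpha$.

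  We first claim that there is a uniform $C_1$ with the following
  property. Let $\alpha$ be an essential geodesic arc, not necessarily
  simple, in a subsurface $U$, with endpoints on $\partial U$. If $s$ is
  a generator, then the class $s(\alpha)$ is represented by a geodesic
  arc $\alpha'$ in $s(U)$ with $\osc(\alpha')\leq\osc(\alpha)+C_1$.

  To see this, represent each generator $s$ by a diffeomorphism. The form
  $s^*\zeta-\zeta$ is exact, so $\osc(s\circ\alpha)-\osc(\alpha)$ is
  uniformly bounded. Now pass to the hyperbolic plane. A lift
  $\tilde\alpha$ joins two boundary lines of a lift of $U$. A lift
  $\tilde s$ is bi-Lipschitz, so it maps these lines into uniform
  neighborhoods of two boundary lines of a lift of the geodesic
  representative of $s(U)$. Move the endpoints of $\tilde s(\tilde\alpha)$
  a uniformly bounded distance onto the latter lines and join them by a
  geodesic segment. By convexity, this segment projects to an arc
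  $\alpha'$ in $s(U)$, which lies in the required class. By the Morse
  lemma, the segment stays uniformly close to $\tilde s(\tilde\alpha)$.
  A primitive of the lift of $\zeta$ is a Lipschitz function, and the
  claim follows.

  Now let $Y$ be a subsurface with $\zeta|_Y=d\theta$. Every point of $Y$
  is joined to $\partial Y$ by a path in $Y$ of length at most $\diam(S)$.
  Continuing along $\partial Y$ for a uniformly bounded time, we reach an
  arc in which $\mu$ crosses $Y$. This arc is no longer than $\mu$. Hence
  there are a uniform $C_2$ and arcs $\alpha_+,\alpha_-$ of $\mu$ in $Y$
  with
  \[ \theta\geq\max\theta-C_2\ \text{ on }\alpha_+,\qquad
     \theta\leq\min\theta+C_2\ \text{ on }\alpha_- . \]
  We may also assume that $\osc\leq C_2$ for all subarcs of curves of
  $\mu$.

  Let $|w|\leq r$ and let $\alpha\in\pi_Y(w)$. The class $w^{-1}(\alpha)$
  is represented by an arc of $\mu$ in $w^{-1}Y$. Applying the claim once
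  for each letter of $w$, we find a representative of $\alpha$ in $Y$ on
  which $\theta$ varies by at most $C_2+C_1r$. If the width of $Y$ exceeds
  $3C_2+C_1r$, then this representative misses $\alpha_+$ or $\alpha_-$.
  So the class $\alpha$ has intersection number zero with an arc of
  $\pi_Y(1)$.
\end{proof}

\section{Rectangles in the Cayley graph}\label{sec:rectangles}
We now use frozen subsurfaces to bound areas from below. As before,
$\Gamma$ is any finitely generated subgroup of $\Map(S)$.

A \emph{relation} is a word in the generators which represents
$1\in\Gamma$. For a relation $\omega$ and $\rho\geq1$, let
$\Area_\rho(\omega)$ be the least number of factors needed to write
$\omega$, in the free group, as a product of conjugates of relations of
length at most $\rho$. It is $\infty$ if there is no such product. The
area of $\omega$ in a finite presentation is defined in the same way,
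with only the defining relators and their inverses allowed. It is at
least $\Area_\rho(\omega)$, where $\rho$ is the length of the longest
relator. The Dehn function assigns to $n$ the largest area of a relation
of length at most $n$.

Let $x,y\in\Gamma$ be pseudo-Anosov on subsurfaces $Y_1,Y_2$. Call
$f\in\Gamma$ \emph{admissible} if $Y_1$ and $fY_2$ have disjoint
interiors. Then $x$ commutes with $fyf^{-1}$. Writing $x,y,f$ as shortest
words, we obtain relations
\[ \omega(f,m)=x^m\cdot fy^mf^{-1}\cdot x^{-m}\cdot fy^{-m}f^{-1}. \]

\begin{lemma}\label{lem:rectangle}
  There are a number $c>0$ and an integer $M\geq1$, depending only on
  $x,y$ and the fixed choices, with the following property. Let $f$ be
  admissible and let $r\geq2$. Suppose that at every $h\in\Gamma$, at
  least one of $Y_1$ and $fY_2$ is $r$-frozen. Then
  \[ \Area_\rho\bigl(\omega(f,m)\bigr)\geq c\,\frac{r\,m^2}{\rho^2} \]
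  whenever $m\geq M(|f|+1)$ and $1\leq\rho\leq r/2$.
\end{lemma}
\begin{proof}
  Put $U_1=Y_1$, $U_2=fY_2$ and $y_f=fyf^{-1}$. We construct two metrics
  on the Cayley graph. For $i=1,2$, call a vertex \emph{$i$-slow} if it
  is at distance at most $r/2$ from a vertex at which $U_i$ is
  $r$-frozen. Give an edge $i$-length $1/r$ if both its endpoints are
  $i$-slow, and $i$-length $1$ otherwise. Let $d_i$ be the resulting path
  metric. We claim that
  \begin{equation}\label{eq:weighted}
    \diam\bigl(\pi_{U_i}(h)\cup\pi_{U_i}(h')\bigr)
    \leq (B+2)\bigl(6\,d_i(h,h')+1\bigr).
  \end{equation}
  Indeed, a path of $i$-length $W$ has at most $W$ edges of $i$-length
  $1$. Deleting them leaves at most $W+1$ subpaths, with at most $Wr$
  edges in total. Since $\lfloor r/2\rfloor\geq r/4$, these subpaths can
  be cut into at most $5W+1$ pieces with at most $r/2$ edges each. Every
  nontrivial piece lies in a ball of radius $r$ at whose center $U_i$ is
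  $r$-frozen. So each piece, and by \eqref{eq:lip} each deleted edge,
  projects to a set of diameter at most $B+2$. This proves
  \eqref{eq:weighted}.

  The four factors of $\omega(f,m)$ divide the corresponding loop at $1$
  into consecutive sides $\sigma_1,\dots,\sigma_4$. Up to orientation,
  \[ \sigma_2=x^m\sigma_4,\qquad \sigma_3=y_f^m\sigma_1 . \]
  Every vertex of $\sigma_4$ is within distance $|f|+|y|$ of a power of
  $y_f$, and $\pi_{U_1}(y_f^j)=\pi_{U_1}(1)$ for all $j$. So
  $\pi_{U_1}(\sigma_4)$ lies within distance $B(|f|+|y|+1)$ of an arc
  $\alpha\in\pi_{U_1}(1)$, and $\pi_{U_1}(\sigma_2)$ lies within the same
  distance of $x^m\alpha$. Likewise, $\pi_{U_2}(\sigma_1)$ and
  $\pi_{U_2}(\sigma_3)$ lie within distance $B(|x|+1)$ of arcs $\beta$ and
  $y_f^m\beta$. Inequality \eqref{eq:pa} holds for $y_f$ with the same
  constant as for $y$. Combining it with \eqref{eq:weighted}, we find $M$
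  and $\epsilon>0$, independent of $f$ and $r$, such that for
  $m\geq M(|f|+1)$ and $D=\epsilon m$ we have
  \[ d_1(\sigma_2,\sigma_4)\geq D,\qquad d_2(\sigma_1,\sigma_3)\geq D . \]

  Define functions on the vertices by
  \[ \psi_1=\min\{D,d_1(\cdot,\sigma_4)\},\qquad
     \psi_2=\min\{D,d_2(\cdot,\sigma_1)\}, \]
  and extend them affinely over the edges. For an edge-loop $\gamma$ put
  $A(\gamma)=\int_\gamma\psi_1\,d\psi_2$. The function $\psi_2$ equals $0$
  on $\sigma_1$ and $D$ on $\sigma_3$, while $\psi_1$ equals $D$ on
  $\sigma_2$ and $0$ on $\sigma_4$. Thus $A$ takes the value $D^2$ on our
  loop.

  On the other hand, $|A(\gamma)|$ is at most the product of the
  $1$-length and the $2$-length of $\gamma$, since subtracting a constant
  from $\psi_1$ does not change $A(\gamma)$. If $\gamma$ has at most
  $\rho\leq r/2$ edges, then by hypothesis there is an $i$ for which all
  its vertices are $i$-slow. Hence $|A(\gamma)|\leq\rho^2/r$. An
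  expression of $\omega(f,m)$ as a product of $N$ conjugates of relations
  of length at most $\rho$ writes our loop, as a one-chain, as a sum of
  $N$ such loops. Therefore $D^2\leq N\rho^2/r$.
\end{proof}

Together with Lemma~\ref{lem:long}, this yields a necessary condition for
a quadratic isoperimetric inequality in an arbitrary subgroup of
$\Map(S)$.

\begin{cor}\label{cor:orbits}
  Suppose that $\Gamma$ satisfies a quadratic isoperimetric inequality and
  contains elements which are pseudo-Anosov on $Y_1$ and on $Y_2$. Then
  the pairs $(Y_1,fY_2)$ with $f\in\Gamma$ admissible lie in finitely many
  $\Gamma$-orbits.
\end{cor}
\begin{proof}
  Let $\rho$ bound the lengths of the relators of a finite presentation,
  and let $r\geq2\rho$. The set $\mathcal E$ of subsurfaces which are not
  $r$-frozen at $1$ is finite. If there are infinitely many orbits, then
  the orbit of some $(Y_1,fY_2)$ misses $\mathcal E\times\mathcal E$. This
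  is precisely the hypothesis of Lemma~\ref{lem:rectangle}. For
  $m=M(|f|+1)$, the relation $\omega(f,m)$ has length at most
  $(2|x|+2|y|+4)m$ and area at least $crm^2/\rho^2$. As $r$ is arbitrary,
  the Dehn function is not quadratically bounded.
\end{proof}

\section{The Dehn function of the Torelli group}\label{sec:torelli}
Theorem~\ref{thm:cubic} follows from the next statement by fixing $\rho$.

\begin{theorem}\label{thm:main}
  Let $g\geq4$, and let $\Gamma<\Map(S)$ be a finitely generated group
  which contains a finite index subgroup of $\I(S)$ and fixes a nonzero
  class $z\in H^1(S;\ZZ)$. Then there are a number $\kappa>0$ and
  relations $\omega_k$, $k\geq1$, of length at most $k/\kappa$ such that
  \[ \Area_\rho(\omega_k)\geq\kappa\,\frac{k^3}{\rho^2}
     \qquad\text{for }1\leq\rho\leq\kappa k . \]
\end{theorem}

We need a supply of partial pseudo-Anosov elements. Write
$G=\gamma_1G\supset\gamma_2G\supset\cdots$ for the lower central series of
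a group $G$. The $j$-th term $\I_j$ of the \emph{Johnson filtration} is
the kernel of the outer action of $\Map(S)$ on
$\pi_1S/\gamma_{j+1}\pi_1S$. Thus $\I_1=\I(S)$, the group $\I_2$ is the
Johnson kernel, and $\gamma_j\I(S)\subset\I_j$. We denote the Dehn twist
about a curve $c$ by $T_c$ and the algebraic intersection form by
$\langle\cdot,\cdot\rangle$.

\begin{lemma}\label{lem:supply}
  If the subsurface $Y$ is a sphere with at least four holes, then every
  $\I_j$ contains an element which is pseudo-Anosov on $Y$.
\end{lemma}
\begin{proof}
  Let $\alpha,\beta$ be curves which fill $Y$; they meet at least twice.
  By Thurston's construction \cite[Chapter~14]{FM12}, the group
  $G=\langle T_\alpha^2,T_\beta^2\rangle$ is free, and each of its elements
  which is not conjugate to a power of a generator is pseudo-Anosov on
  $Y$. Since $\langle\alpha,\beta\rangle=0$, the two twists commute on
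  homology, and $[G,G]\subset\I(S)$. Take any nontrivial element of
  $\gamma_j[G,G]$.
\end{proof}

Let $g\geq4$. We decompose $S$ into two four-holed spheres $Y_1,Y_2$ and a
connected surface $Z$ of genus $g-3$ with two boundary components. The
surfaces $Y_1$ and $Y_2$ are glued to each other along three curves
$a,a',a''$, and the fourth boundary curve of each is glued to $Z$. Let
$\ell$ be a simple closed curve which consists of one arc in $Y_1$ and one
arc in $Y_2$, both joining $a$ to $a'$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $b,b^*$ be simple closed curves in $Z$ which meet once. We may
  assume that $z$ is primitive. As $\Map(S)$ is transitive on primitive
  classes, the decomposition can be chosen so that
  $z=\langle\cdot,b^*\rangle$. Then $z$ vanishes on $Y_1\cup Y_2$ and
  $z(b)=\pm1$.

  Choose two disjoint arcs from $a$ to $b$ whose interiors miss $a\cup b$
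  and which arrive at $b$ from opposite sides. The first runs through
  $Y_2$ and $Z$, and the second through $Y_1$ and $Z$. Let $c_1$ and $c_2$
  be the band sums of $a$ and $b$ along the first and the second arc. The
  curve $c_i$ is disjoint from $Y_i$. Moreover, $c_1\cup c_2$ is the
  boundary of a regular neighborhood of the union of $a$, $b$ and the two
  arcs. So $c_1$ and $c_2$ are disjoint and homologous, and their class is
  of the form $\pm a\pm b$.

  Choose $N\geq1$ such that, with $t_i=T_{c_i}^N$, the bounding pair map
  $f=t_1t_2^{-1}$ lies in $\Gamma$. By Lemma~\ref{lem:supply} there are
  $x,y\in\Gamma$ which are pseudo-Anosov on $Y_1,Y_2$. Since $t_1$ and
  $t_2$ commute and $t_i$ preserves $Y_i$, we have
  \[ (Y_1,f^kY_2)=t_1^k(Y_1,Y_2). \]
  In particular, $f^k$ is admissible. Furthermore,
  \[ z(t_1^k\ell)=z(\ell)\pm Nk\,\langle\ell,c_1\rangle\,z(c_1)=\pm Nk . \]

  Let $h\in\Gamma$ be arbitrary. As $h$ and $f$ fix $z$, this class
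  vanishes on each of the subsurfaces $h^{-1}Y_1$ and $h^{-1}f^kY_2$. The
  curve $h^{-1}t_1^k\ell$ is homotopic to a concatenation of a path in the
  first subsurface and a path in the second, and the integral of $\zeta$
  over it is $\pm Nk$. Hence one of the two subsurfaces has width at least
  $k/2$. Put $r=k/(2C)$ and assume that $r\geq2$. By
  Lemma~\ref{lem:wide}, one of $Y_1$ and $f^kY_2$ is $r$-frozen at $h$.

  Thus Lemma~\ref{lem:rectangle} applies to
  \[ \omega_k=\omega\bigl(f^k,M(|f|+1)k\bigr). \]
  The length of this relation is bounded linearly in $k$, and
  $\Area_\rho(\omega_k)\geq ck^3/(2C\rho^2)$ for $1\leq\rho\leq k/(4C)$.
  If $r<2$, this range of $\rho$ is empty.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:npc}]
  The first statement holds because a quadratic isoperimetric inequality
  is invariant under quasi-isometry. The second follows from Gromov's loop
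  division argument \cite[5.F]{Gr93}. Consider an asymptotic cone with
  scaling factors $k_n$, which we may take to be integers. The loops
  $\omega_{k_n}$, rescaled and parametrized at constant speed, define a
  Lipschitz loop in the cone. Suppose that it bounds a continuous disk.
  Triangulate the disk finely, represent the vertices by sequences in the
  group, with those on the boundary chosen on $\omega_{k_n}$, and represent
  the interior edges by geodesics. For almost every $n$, this divides
  $\omega_{k_n}$ into a fixed number of loops of length at most
  $\kappa k_n$. But by Theorem~\ref{thm:main}, at least $k_n/\kappa$ such
  loops are needed.
\end{proof}

For the deeper terms of the filtration we replace $z$ by a homomorphism to
a nilpotent group. We use the following facts on Johnson homomorphisms
\cite{J80,Mor93}. Remove an open disk from $S$, and let $\I_j'$ be the
group of mapping classes of the bordered surface which act trivially on its
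fundamental group modulo $\gamma_{j+1}$. This group maps into $\I_j$. For
$u\in\I_j'$, the rule $\alpha\mapsto u(\alpha)\alpha^{-1}$ defines a
derivation $\tau_j(u)$ of degree $j$ of the free Lie algebra on
$H_1(S;\ZZ)$. The map $\tau_j$ is a homomorphism with kernel $\I'_{j+1}$,
and the maps $\tau_j$ take group commutators to brackets of derivations.
If curves $c,c'$ bound a two-holed torus containing curves $p,q$ with
$\langle p,q\rangle=1$, then $\tau_1(T_cT_{c'}^{-1})$ is, up to sign, the
derivation
\[ c\wedge p\wedge q\colon\ h\mapsto
   \langle c,h\rangle[p,q]+\langle p,h\rangle[q,c]
   +\langle q,h\rangle[c,p]. \]

\begin{proof}[Proof of Theorem~\ref{thm:below}]
  Let $g\geq5$ and $j\geq2$. The surface $Z$ contains a one-holed surface
  $Z_0$ of genus two, with standard generators $b,b^*,e,e^*$. Let
  $E\subset Z_0$ be the one-holed torus containing $b,b^*$. For $i=1,2$,
  form the band sum of $a$ and $\partial E$ along an arc which avoids the
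  interior of $Y_i$. Together with $a$, it defines a bounding pair map
  $v_i$ which preserves $Y_i$. In the same way, a band sum of $e$ and
  $\partial E$ defines a bounding pair map $w$ supported in $Z_0$. We
  remove a disk outside the three two-holed tori involved. After inverting
  some of these maps if necessary,
  \[ \tau_1(v_1)=\tau_1(v_2)=a\wedge b\wedge b^*,\qquad
     \tau_1(w)=e\wedge b\wedge b^* . \]

  Let $u_i=[w,[w,\dots,[w,v_i]\dots]]$, with $j-2$ copies of $w$. Then
  $u_i$ preserves $Y_i$, and $u_1,u_2\in\I'_{j-1}$ have the same image
  under $\tau_{j-1}$. So $f_k=u_1^ku_2^{-k}$ defines an element of $\I_j$.
  It is admissible, since $(Y_1,f_kY_2)=u_1^k(Y_1,Y_2)$.

  The derivation $\tau_1(w)$ kills $\ell$ and acts as $-\mathrm{ad}\,e$ on
  $b,b^*,e$, while $\tau_1(v_1)$ sends $\ell$ to $\pm[b,b^*]$. Hence
  \[ \tau_{j-1}(u_1)(\ell)=\pm(\mathrm{ad}\,e)^{j-2}[b,b^*]. \]
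  Let $F$ be the free group on $s,t$ and put $Q=F/\gamma_{j+1}F$. Define
  $\varphi\colon\pi_1S\to Q$ by collapsing the complement of $Z_0$ to a
  point and sending $b,b^*,e,e^*$ to $s,t,t,s$. This homomorphism kills
  every loop in $Y_1\cup Y_2$. By the last formula,
  $\varphi(u_1^k\ell)=\eta^k$, where
  $\eta=\pm(\mathrm{ad}\,t)^{j-2}[s,t]$ is a central element of infinite
  order.

  Suppose that for infinitely many $k$ there is an $h_k\in\I_j$ which maps
  $(Y_1,f_kY_2)$ to one fixed pair $(U_1,U_2)$. The group $\I_j$ preserves
  $\varphi$ up to conjugation. So $\varphi$ kills $\pi_1U_1$ and
  $\pi_1U_2$, and $\varphi(h_ku_1^k\ell)=\eta^k$. However, the curve
  $h_ku_1^k\ell$ consists of one arc in $U_1$ and one arc in $U_2$. The
  conjugacy class of its image in $Q$ is therefore determined by the
  ordered pair of boundary curves which it crosses. This leaves finitely
  many possibilities, a contradiction. The theorem now follows from
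  Lemma~\ref{lem:supply} and Corollary~\ref{cor:orbits}.
\end{proof}

\section{Groups containing the Torelli group}\label{sec:above}
It remains to prove Theorem~\ref{thm:above}. Subgroups of finite index in
$\Map(S)$ satisfy a quadratic isoperimetric inequality by \cite{Mo95}. For
the converse, let $g\geq4$ and let $\Gamma\supset\I(S)$ satisfy such an
inequality. We use Corollary~\ref{cor:orbits} to produce many unipotent
elements in the image $\Lambda<\Sp(2g,\ZZ)$ of $\Gamma$.

Put $H=H_1(S;\QQ)$. For $u,v\in H$ with $\langle u,v\rangle=0$, let
$u\cdot v$ be the endomorphism
\[ h\mapsto\langle u,h\rangle v+\langle v,h\rangle u . \]
For an isotropic subspace $L$, let $\Sym(L)$ be the span of all $u\cdot v$
with $u,v\in L$. If $L$ is Lagrangian, then $n\mapsto1+n$ identifies the
additive group $\Sym(L)$ with the pointwise stabilizer of $L$ in $\Sp(H)$.
Call $n\in\Sym(L)$ \emph{available} if $1+Nn\in\Lambda$ for some integer
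$N\geq1$. The available elements form a linear subspace
$V_L\subset\Sym(L)$.

\begin{lemma}\label{lem:unipotent}
  Let $e_1,\dots,e_g,e_1^*,\dots,e_g^*$ be a symplectic basis of
  $H_1(S;\ZZ)$ and let $L$ be the span of $e_1,\dots,e_g$. Then there is
  an $n\in V_L$ with $\langle ne_1^*,e_2^*\rangle\neq0$.
\end{lemma}
\begin{proof}
  This time we decompose $S$ into two $g$-holed spheres $Y_1,Y_2$ and two
  pairs of pants $Z_1,Z_2$. Glue $Z_i$ to $Y_i$ along two curves
  $a_i,a_i'$, and to $Y_{3-i}$ along its third boundary curve. Glue $Y_1$
  to $Y_2$ along the remaining $g-3$ curves. The $g+3$ curves of this
  decomposition span a Lagrangian, and the quotient of $H_1(S;\ZZ)$ by
  their span is the first homology of the dual graph.

  Let $\ell_i$ be a curve in the interior of $Y_i\cup Z_i$ which crosses
  $a_i$ and $a_i'$ once each. The curves $\ell_1,\ell_2$ define disjoint
  embedded cycles in the dual graph, and these extend to a basis of its
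  homology. Since $\Map(S)$ is transitive on symplectic bases, we may
  assume that the Lagrangian is $L$ and that $\ell_i\equiv e_i^*$ modulo
  $L$. Then $\langle ne_1^*,e_2^*\rangle=\langle n\ell_1,\ell_2\rangle$ for
  all $n\in\Sym(L)$.

  The complement of $Y_i$ is connected. It has $a_i$ as a boundary
  component and contains $a_{3-i}$ as a nonseparating curve. So it contains
  a band sum $c_i$ of these two curves with homology class $a_1+a_2$, for
  any fixed choice of orientations. Put $t_i=T_{c_i}$. Then
  $f_k=t_1^kt_2^{-k}$ lies in $\I(S)$, and $(Y_1,f_kY_2)=t_1^k(Y_1,Y_2)$.
  By Lemma~\ref{lem:supply} and Corollary~\ref{cor:orbits}, these pairs lie
  in finitely many $\Gamma$-orbits. This remains true if we label and
  orient the boundary curves. Hence there are $k\neq k'$ and $h\in\Gamma$
  such that $\phi=t_1^{-k}ht_1^{k'}$ preserves every oriented curve of the
  decomposition, and therefore each of the four pieces.

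  On homology, $\phi$ and $t_1$ act as $1+n_\phi$ and $1+n_t$ with
  $n_\phi,n_t\in\Sym(L)$. So $n=n_\phi+(k-k')n_t$ is available. The curve
  $\phi(\ell_1)$ lies in $Y_1\cup Z_1$ and misses $\ell_2$, whence
  $\langle n_\phi\ell_1,\ell_2\rangle=0$. On the other hand,
  $\langle n_t\ell_1,\ell_2\rangle
  =\pm\langle c_1,\ell_1\rangle\langle c_1,\ell_2\rangle=\pm1$. Thus $n$ is
  as required.
\end{proof}

\begin{lemma}\label{lem:codim}
  \begin{enumerate}[i)]
  \item If $L\subset H$ is Lagrangian and $h\in H\setminus L$, then
    $V_Lh=\{nh\mid n\in V_L\}$ has codimension at most one in $L$.
  \item No finite index subgroup of $\Lambda$ preserves a subspace
    $0\neq D\subsetneq H$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Choose a symplectic basis as in Lemma~\ref{lem:unipotent} such that $h$
  is a multiple of $e_1^*$ modulo $L$. If the codimension is at least two,
  then $V_Lh$ is orthogonal to a primitive integral vector in the span of
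  $e_2^*,\dots,e_g^*$. After a change of basis which keeps $L$ and $e_1^*$,
  this vector is $e_2^*$. This contradicts Lemma~\ref{lem:unipotent} and
  proves \textit{i)}.

  A subspace $D$ as in \textit{ii)} is invariant under all available
  elements. Choose $0\neq h\in D$ and two transverse Lagrangians which do
  not contain $h$. By \textit{i)}, each of them meets $D$ in dimension at
  least $g-1$, so $\dim D\geq2g-2$. The same argument applies to $D^\perp$,
  and this is impossible for $g>2$.
\end{proof}

\begin{lemma}\label{lem:transvection}
  There are linearly independent $u,v\in H$ with $\langle u,v\rangle=0$
  such that $v\cdot v$ and $u\cdot v$ are available.
\end{lemma}
\begin{proof}
  Let $P$ be isotropic of dimension $g-1$, and let $p,q\in P^\perp$ satisfy
  $\langle p,q\rangle=1$. Put $L=P+\QQ p$ and $L'=P+\QQ q$. An element of
  $\Sym(L)$ has the form $\lambda\,p\cdot p+p\cdot u+n_0$ with $u\in P$ and
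  $n_0\in\Sym(P)$, and it maps $q$ to $2\lambda p+u$. By
  Lemma~\ref{lem:codim}, the subspace $W=V_Lq\cap P$ has codimension at
  most one in $P$. For each $u\in W$ there is an available element
  $n\in p\cdot u+\Sym(P)$. Symmetrically, there is a subspace $W'\subset P$
  of codimension at most one such that for each $v\in W'$ there is an
  available element $n'\in q\cdot v+\Sym(P)$.

  Both $n$ and $n'$ vanish on $P$ and have square zero, and
  \[ nn'(h)=\langle v,h\rangle u,\qquad n'n(h)=-\langle u,h\rangle v . \]
  In particular, all products of three factors $n,n'$ vanish. So the
  commutator of $1+Nn$ and $1+Nn'$ is $1+N^2\,u\cdot v$, and $u\cdot v$ is
  available for all $u\in W$ and $v\in W'$. Since $\dim P\geq3$, we can
  choose $0\neq v\in W\cap W'$ and $u\in W\setminus\QQ v$.
\end{proof}

We conclude with the help of two known results.
\begin{enumerate}
\item \cite[Lemme~5.11]{De74} A Lie subalgebra of $\mathfrak{sp}(H)$ which
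  acts irreducibly on $H$ and is generated by elements of the form
  $v\cdot v$ equals $\mathfrak{sp}(H)$.
\item \cite[Theorem~1.2]{SV14} Let a Zariski dense subgroup of
  $\Sp(2g,\ZZ)$ contain transvections $C_1,C_2,C_3$ whose directions span
  a three-dimensional subspace $E$ which is not isotropic. Suppose that the
  group generated by the restrictions $C_i|_E$ contains a nontrivial
  element of the unipotent radical of the isometry group of $E$. Then the
  subgroup has finite index.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:above}]
  Let $\T$ be the set of all $v\neq0$ such that $v\cdot v$ is available.
  It is nonempty and $\Lambda$-invariant, so it spans $H$ by
  Lemma~\ref{lem:codim}. Make $\T$ into a graph by joining vectors which
  are not orthogonal. The spans of the components are mutually orthogonal
  and their sum is $H$, so the sum is direct. They are permuted by
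  $\Lambda$, and hence Lemma~\ref{lem:codim} shows that $\T$ is connected.

  A nonzero subspace which is invariant under all $v\cdot v$ with $v\in\T$
  is not orthogonal to all of $\T$. It therefore contains a vector of
  $\T$, and with each such vector all its neighbors. So it equals $H$. The
  Lie algebra of the Zariski closure of $\Lambda$ contains these elements
  $v\cdot v$. By (1), the group $\Lambda$ is Zariski dense.

  Let $u,v$ be as in Lemma~\ref{lem:transvection}, and choose $w\in\T$
  with $\langle v,w\rangle=1$. Adding a multiple of $v$ to $u$, we may
  assume that $\langle u,w\rangle=0$. Then $u,v,w$ span a three-dimensional
  space $E$ with radical $\QQ u$. For some $N\geq1$, the map
  $1+N\,u\cdot v$ lies in $\Lambda$. It sends $w$ to $w'=w+Nu$, so
  $w'\in\T$. Hence for a suitable $N'\geq1$ the transvections
  \[ C_1=1+N'\,v\cdot v,\qquad C_2=1+N'\,w\cdot w,\qquad
     C_3=1+N'\,w'\cdot w' \]
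  lie in $\Lambda$. On $E$ we have
  $C_3C_2^{-1}(h)=h+2NN'\langle w,h\rangle u$. This map is not the
  identity, but it is trivial on $\QQ u$ and on $E/\QQ u$, so it belongs to
  the unipotent radical. By (2), the group $\Lambda$ has finite index in
  $\Sp(2g,\ZZ)$, and so $\Gamma$ has finite index in $\Map(S)$.
\end{proof}

Our arguments give no upper bounds, so they do not decide whether the
exponent $3$ is sharp, and they leave genus $3$ open. We finish with some
further groups to which they apply.

\begin{example}
  Let $g\geq4$. The stabilizer in $\Map(S)$ of a primitive homology class
  acts on the complex of curves in that class with finitely many orbits of
  cells and finitely presented cell stabilizers. This complex is simply
  connected \cite{Ga26b}, so the stabilizer is finitely presented. By
  Theorem~\ref{thm:cubic}, its Dehn function is at least cubic.

  Next let $V$ be a handlebody with boundary $S$. The group generated by
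  the handlebody group $\Map(V)$ and $\I(S)$ preserves a Lagrangian. By
  Theorem~\ref{thm:above}, it does not satisfy a quadratic isoperimetric
  inequality.

  Finally, choose $V$ so that the curves $b$, $\partial Y_1$ and
  $\partial Y_2$ in the proof of Theorem~\ref{thm:main} bound disks. Then
  $x,y,t_1,t_2$ all lie in $\Map(V)$. The groups $\langle x,t_2\rangle$ and
  $\langle y,t_1\rangle$ commute, and $[x^m,f^ky^mf^{-k}]$ is already
  trivial in the corresponding product of two free groups. So these
  relations have at most quadratic area in the handlebody group. Their
  cubic area in the Torelli group, for $m$ a large multiple of $k$, has a
  different source from the exponential areas found in \cite{HH18}.
\end{example}

\begin{thebibliography}{ABDDY13}

\bibitem[ABDDY13]{ABDDY13} A.~Abrams, N.~Brady, P.~Dani, M.~Duchin,
R.~Young, {\em Pushing fillings in right-angled Artin groups},
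J. Lond. Math. Soc. 87 (2013), 663--688.

\bibitem[Be06]{Be06} J.~Behrstock, {\em Asymptotic geometry of the mapping
class group and Teichm\"uller space}, Geom. Topol. 10 (2006), 1523--1578.

\bibitem[BHS19]{BHS19} J.~Behrstock, M.~Hagen, A.~Sisto,
{\em Hierarchically hyperbolic spaces II: Combination theorems and the
distance formula}, Pacific J. Math. 299 (2019), 257--338.

\bibitem[BH99]{BH99} M.~Bridson, A.~Haefliger, {\em Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem[BFP11]{BFP11} N.~Broaddus, B.~Farb, A.~Putman, {\em Irreducible
Sp-representations and subgroup distortion in the mapping class group},
Comment. Math. Helv. 86 (2011), 537--556.

\bibitem[De74]{De74} P.~Deligne, {\em La conjecture de Weil I},
Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem[E92]{E92} D.~Epstein, J.~Cannon, D.~Holt, S.~Levy, M.~Paterson,
W.~Thurston, {\em Word processing in groups}, Jones and Bartlett, 1992.

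\bibitem[FM12]{FM12} B.~Farb, D.~Margalit, {\em A primer on mapping class
groups}, Princeton Univ. Press, 2012.

\bibitem[Ga26a]{Ga26a} A.~Gaifullin, {\em Finite generation, algebraicity,
and representation stability for homology of Torelli groups},
arXiv:2606.13517.

\bibitem[Ga26b]{Ga26b} A.~Gaifullin, {\em On a theorem by Minahan},
arXiv:2612.43818.

\bibitem[Gr93]{Gr93} M.~Gromov, {\em Asymptotic invariants of infinite
groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[HH11a]{HH11a} U.~Hamenst\"adt, S.~Hensel, {\em The geometry of the
handlebody groups I: Distortion}, arXiv:1101.1838.

\bibitem[HH11b]{HH11b} U.~Hamenst\"adt, S.~Hensel, {\em Isoperimetric
inequalities for the handlebody groups}, arXiv:1109.5255.

\bibitem[HH18]{HH18} U.~Hamenst\"adt, S.~Hensel, {\em The geometry of the
handlebody groups II: Dehn functions}, arXiv:1804.11133.

\bibitem[Ha08]{Ha08} A.~Hatcher, {\em The cyclic cycle complex of a
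surface}, preprint, 2008.

\bibitem[Ir12]{Ir12} I.~Irmer, {\em Geometry of the homology curve complex},
J. Topol. Anal. 4 (2012), 335--359.

\bibitem[J80]{J80} D.~Johnson, {\em An abelian quotient of the mapping class
group $\I_g$}, Math. Ann. 249 (1980), 225--242.

\bibitem[J83]{J83} D.~Johnson, {\em The structure of the Torelli group I:
A finite set of generators for $\I$}, Ann. of Math. 118 (1983), 423--442.

\bibitem[MM99]{MM99} H.~Masur, Y.~Minsky, {\em Geometry of the complex of
curves I: Hyperbolicity}, Invent. Math. 138 (1999), 103--149.

\bibitem[MM00]{MM00} H.~Masur, Y.~Minsky, {\em Geometry of the complex of
curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000), 902--974.

\bibitem[Mor93]{Mor93} S.~Morita, {\em Abelian quotients of subgroups of the
mapping class group of surfaces}, Duke Math. J. 70 (1993), 699--726.

\bibitem[Mo95]{Mo95} L.~Mosher, {\em Mapping class groups are automatic},
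Ann. of Math. 142 (1995), 303--384.

\bibitem[SV14]{SV14} S.~Singh, T.~N.~Venkataramana, {\em Arithmeticity of
certain symplectic hypergeometric groups}, Duke Math. J. 163 (2014),
591--617.

\end{thebibliography}
\end{document}
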